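\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate,geometry}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}\newcommand{\W}{\mathcal W}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Gibbs measures and KP-II equation]{Invariant Gibbs measures for the
periodic Kadomtsev--Petviashvili II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gibbs measures, KP-II, integrable systems}

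\begin{document}

\begin{abstract}
We consider the KP-II equation on the two dimensional torus. It is completely
integrable, but its higher local integrals of motion are not coercive and do not
define Gibbs measures. We use instead the areas of the real ovals of the Floquet
curve of the heat operator. For every real $s\ge20$ a weighted sum of these areas
equals $\frac12\|u\|_{H^s}^2$ plus a remainder which converges almost surely for
the Gaussian measure with covariance $(-\Delta)^{-s}$. We prove that the
associated Gibbs measure is equivalent to the Gaussian one and is invariant under
the flow, with no restriction on the size of the data. In particular the Gaussian
measure is quasi-invariant and almost every solution is recurrent.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Kadomtsev--Petviashvili II equation (KP-II) with
periodic boundary conditions:
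\begin{equation}\label{kp}
\begin{cases}
u_t+u_{xxx}+\partial_x^{-1}u_{yy}+6uu_x=0,\\
u(x,y,0)=u_0(x,y),
\end{cases}
\end{equation}
where $u:\T^2\times\R\to\R$ has zero mean in $x$ and $\T=\R/2\pi\Z$.

The equation was introduced in \cite{KP} to describe long waves that depend weakly
on the transverse variable, such as shallow water waves with small surface
tension. It has a Lax pair \cite{Dr} and infinitely many integrals of motion. Our
purpose is to construct invariant measures for \eqref{kp} that are equivalent to
Gaussian measures of arbitrarily high regularity.

Gibbs measures for dispersive equations go back to Lebowitz, Rose and Speer
\cite{LRS} and to Bourgain \cite{B94}. For an integrable equation one may hope for
a measure at each level of regularity. Such families were obtained by Zhidkov
\cite{Zh} for KdV and cubic NLS, by Deng, Tzvetkov and Visciglia \cite{TV,DTV} for
the Benjamin--Ono equation, and by Genovese, Luc\`a and Valeri \cite{GLV,GLV2} for
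the derivative NLS equation. More recent constructions use non local integrals of
motion \cite{CF,Tz24}. All these equations are posed in one space dimension.

For KP-II there is an immediate obstruction. With $\int$ denoting the average on
$\T^2$, the first integrals of motion are
\[
\tfrac12\int u^2,\qquad \tfrac12\int u\,\partial_x^{-1}u_y,\qquad
\tfrac12\int\big(u_x^2-(\partial_x^{-1}u_y)^2\big)-\int u^3 .
\]
Already the Hamiltonian has an indefinite quadratic part, and the mass is regarded
as the only usable quantity in this sequence; see the discussion in \cite{HST}.
The mass corresponds to white noise, which lives below $H^{-1}(\T^2)$.

Bourgain \cite{B93} proved global well-posedness of \eqref{kp} in $H^\sigma$ for
all $\sigma\ge0$. Herr, Schippa and Tzvetkov \cite{HST} extended the local theory
slightly below $L^2$, and Tzvetkov \cite{Tz04} gave polynomial in time bounds for
Sobolev norms. Krichever \cite{Kr} and Feldman, Kn\"orrer and Trubowitz \cite{FKT}
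developed the spectral theory of the periodic heat operator, which yields almost
periodicity of real analytic solutions. These form a null set for the Gaussian
measures considered here. On the statistical side, de Suzzoni and Tzvetkov
\cite{dST,dS} expanded the low order moments of small random solutions on long but
finite time intervals. As far as we know, neither an invariant measure equivalent
to a non degenerate Gaussian measure, nor the quasi-invariance (in the sense of
\cite{Tz15}) of such a Gaussian measure, has been obtained for \eqref{kp}.

\subsection{Set up and Main Result}

Let $e_a=e^{i(a_1x+a_2y)}$, $\hat u(a)=\int ue_{-a}$, $\la a\ra=1+|a|$ and
\[
\Z^2_*=\{a\in\Z^2:a_1\ne0\},\qquad \Z^2_+=\{a\in\Z^2:a_1>0\}.
\]
We write $H^\sigma$ for the space of real functions with frequencies in $\Z^2_*$
and finite norm $\|u\|_\sigma^2=\sum|a|^{2\sigma}|\hat u(a)|^2$. The $L^2$ norm of
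any function is denoted by $\|\cdot\|_0$. The projection on the frequencies
$|a|_\infty\le N$ is $P_N$, with $P_\infty$ the identity, and
$\Lambda_N=\{a\in\Z^2_*:|a|_\infty\le N\}$. Throughout the paper
\[
s\ge20,\qquad \sigma=s-2,\qquad B_K=\{u\in H^\sigma:\|u\|_\sigma\le K\},\quad K\ge1 .
\]
By \cite{B93}, equation \eqref{kp} defines a group $(\Phi_t)_{t\in\R}$ of
homeomorphisms of $H^\sigma$, with continuous orbits, which preserves $\|u\|_0$.

Let $(g_a)_{a\in\Z^2_+}$ be independent standard complex Gaussian variables and
$g_{-a}=\bar g_a$. The Gaussian measure $\gamma_s$ is the law on $H^\sigma$ of
$\sum_{a\in\Z^2_*}|a|^{-s}g_ae_a$. Formally it is proportional to
$e^{-\frac12\|u\|_s^2}du$.

We now define the integrals of motion. Set $\nu=1/\sqrt3$ and
$\D=\{z\in\C:|z|\le\frac18\}$. For $a=(m,n)\in\Z^2_+$ and $z\in\C$ let $L_{a,z}$ be
the Fourier multiplier with symbol
\begin{equation}\label{symbol}
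L_{a,z}(b)=b_1(b_1-m)+i\nu\Big(b_2-\frac{nb_1}m\Big)
+\Big(1-\frac{b_1}m\Big)z+\frac{b_1}m\bar z .
\end{equation}
This is the heat operator $\nu\partial_y-\partial_x^2$ conjugated by an
exponential, chosen so that $L_{a,z}(0)=z$ and $L_{a,z}(a)=\bar z$. We put
\[
O_a(u)=\{z\in\D: L_{a,z}-u\text{ has a non trivial kernel in }L^2(\T^2;\C)\},
\qquad J_a(u)=\frac1\pi\,|\operatorname{conv}O_a(u)| ,
\]
where $|\operatorname{conv}\cdot|$ is the area of the convex hull. Thus
$0\le J_a\le\frac1{64}$. For large $a$ the set $O_a(u)$ is close to a circle of
radius about $|\hat u(a)|$.

Fix a smooth $\chi\ge0$ supported in $[\frac12,2]$ with $\sum_M\chi(r/M)=1$ for
$r\ge1$. Here and below $M$ runs over $1,2,4,\dots$. Define
\[
E_M(u)=\sum_{a\in\Z^2_+}\chi\Big(\frac{|a|}M\Big)|a|^{2s}J_a(u),\qquad
H_M(u)=\sum_{a\in\Z^2_+}\chi\Big(\frac{|a|}M\Big)|a|^{2s}|\hat u(a)|^2,\qquad
R_M=E_M-H_M .
\]
Then $\sum_MH_M=\frac12\|u\|_s^2$, and the formal measure $\exp(-\sum_ME_M)\,du$
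corresponds to the densities
\[
G_{s,N}(u)=\exp\Big(-\sum_{M\le N}R_M(u)\Big).
\]
Our main result reads as follows.

\begin{theorem}\label{main}
Let $s\ge20$.
\begin{enumerate}[(a)]
\item As $N\to\infty$, $G_{s,N}$ converges $\gamma_s$-a.s.\ to a function $G_s$
with $0<G_s<\infty$. For every $K$ and every $p<\infty$ the convergence holds in
$L^p(B_K,\gamma_s)$, and $G_s^{-1}\in L^p(B_K,\gamma_s)$.
\item The Gibbs measure $\rho_s=G_s\gamma_s$ is invariant:
$\rho_s(\Phi_t\Omega)=\rho_s(\Omega)$ for all $t\in\R$ and all Borel sets
$\Omega\subset H^\sigma$.
\item The invariant sets $X_K=\{u:\Phi_tu\in B_K\text{ for all }t\}$ exhaust
$H^\sigma$ and have finite $\rho_s$-measure. Hence \eqref{kp} has an invariant
probability measure equivalent to $\gamma_s$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $s\ge20$. Then $(\Phi_t)_*\gamma_s=(G_s/G_s\circ\Phi_{-t})\,\gamma_s$, and this
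density is bounded in $L^p(X_K,\gamma_s)$ uniformly in $t\in\R$, for all $K$ and
all $p<\infty$. For $\gamma_s$-a.e.\ $u$ there are times $t_j\to\infty$ such that
$\Phi_{t_j}u\to u$ in $H^{s'}$ for every $s'<s-1$.
\end{corollary}

\begin{remark}
The number $20$ comes from crude error estimates. The flow of \cite{B93} is defined
$\gamma_s$-a.s.\ for all $s>1$, and we prove nothing for $1<s<20$.
\end{remark}

\subsection{Strategy of the Proof}

We follow the scheme of Genovese, Luc\`a and Valeri \cite{GLV}, which in turn builds
on \cite{Zh,TV}. One writes an integral of motion as a Sobolev norm plus a
remainder, and isolates in the remainder the terms that cannot be bounded on the
support of the Gaussian measure. Lower order integrals of motion control everything
else, and the isolated terms are handled by the Wick formula and
hypercontractivity.

In \cite{GLV} the structure of the integrals of motion comes from an algebraic
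recursion. In Section \ref{sec:str} we obtain it from a reduction of $L_{a,z}-u$ to
a $2\times2$ matrix. Reductions of this kind underlie the perturbation theory of
\cite{Kr,FKT} and the gap estimates of \cite{KM,DM,Po} in one dimension. Areas of
ovals are the natural candidates for action variables; compare \cite{KO} in a
discrete setting. We find that, up to a negligible error,
$J_a(u)=|\widehat{f_au}(a)|^2$, where $f_a$ depends only on the low frequencies of
$u$ and
\[
f_a=1+O(k_a^{-1}),\qquad k_a=|a_1|+|a_2|/|a_1| .
\]
This gain is too weak, since both $\sum k_a^{-2}$ and $\sum k_a^{-3}$ diverge on
$\Z^2_+$. Two cancellations compensate for it. First, $f_a$ has modulus one up to
$O(k_a^{-2})$. Second, its $L^2$ norm equals one up to a summable error. The second
fact is the reason for working with the area of $O_a$ rather than its diameter.

In Section \ref{sec:sob} we prove the auxiliary a priori bound that allows us to
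cut off on invariant sets. In Section \ref{sec:con} we condition on the low
frequencies, so that $R_M$ becomes a Gaussian quadratic form, and we estimate its
trace and its Hilbert--Schmidt norm. In Section \ref{sec:fin} we deduce invariance
from the almost conservation of $\sum E_M$ along the Galerkin flow, an idea due to
\cite{Zh,NORS,DTV}. Appendix \ref{app} collects the Gaussian estimates.

The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $s$, $\chi$ and
$K$, and never on $a$, $M$, $N$ or $p$.

\section{Structure of the integrals of motion of the KP-II equation}\label{sec:str}

This section is deterministic. We first check that the $J_a$ are conserved. Then
we approximate $E_M$ by a quadratic form in the high frequencies
(Proposition \ref{structure}).

\subsection{The Lax pair}

\begin{lemma}\label{iso}
Let $u(t)=\Phi_tu_0$ with $u_0\in H^\sigma$, and let
$L=\nu\partial_y-\partial_x^2-2\mu\partial_x+\lambda$ with $\mu,\lambda\in\C$. If
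$L-u(t)$ has a non trivial kernel for one $t$, then it has one for every $t$. In
particular each $J_a$ is conserved. Moreover $J_a$ is a Borel function on
$H^\sigma$.
\end{lemma}

\begin{proof}
Set
\[
\mathcal B=-4(\partial_x+\mu)^3-6u(\partial_x+\mu)-3u_x-3\nu\partial_x^{-1}u_y
-12(\Re\mu)(L-u).
\]
Expanding the commutator and using $3\nu^2=1$ we get
\[
[\mathcal B,L-u]=u_{xxx}+\partial_x^{-1}u_{yy}+6uu_x=\partial_t(L-u).
\]
The last term of $\mathcal B$ does not affect the commutator. Because of it,
\[
\mathcal B=-4\partial_x^3-12i(\Im\mu)\partial_x^2+12|\mu|^2\partial_x
-12\nu(\Re\mu)\partial_y-6u\partial_x+f
\]
with $f\in C(\R;H^{17}(\T^2;\C))$. The first four terms are skew-adjoint with
constant coefficients. By the energy method $\phi_t=\mathcal B\phi$ is then well
posed, in both time directions, in $H^j(\T^2;\C)$ for $0\le j\le10$.

Since $|L(b)|\gtrsim|b|$ for large $b$, the kernel of $L-u(t)$ lies in $H^{10}$. If
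$\phi$ solves $\phi_t=\mathcal B\phi$, so does $(L-u)\phi$. Hence the evolution maps
kernels bijectively onto kernels. Each $L_{a,z}$ is of the form $L$, so $O_a(u(t))$
does not depend on $t$.

The same lower bound on the symbol and Rellich's theorem show that
$\{(z,u):z\in O_a(u)\}$ is closed. Therefore $J_a$ is upper semicontinuous.
\end{proof}

\subsection{Estimates on the symbol}

For $a\in\Z^2_*$ we have $k_a\le2|a|$ and
\begin{equation}\label{k1}
k_a^2\ge|a|,\qquad |a_1|k_a\ge|a|,\qquad
\sum_{a\in\Z^2_*,\ |a|_\infty=j}k_a^{-2}\lesssim j^{-1/2}.
\end{equation}
The last bound follows from the second one and $k_a\ge|a_1|$. We define $k_a$ by
the same formula for $a\in\R^2$, with $k_a=\infty$ if $a_1=0$. If $|a|\ge1$ then
$k_a\ge1$, and for $c\in\Z^2_*$ the inequality $|a_1|\le\la a-c\ra|c_1|$ gives
\begin{equation}\label{k2}
k_c\le3\la a-c\ra k_a .
\end{equation}

Let $a=(m,n)\in\Z^2_+$ and $L_a=L_{a,0}$. We set $\varpi_a(b)=|L_a(b)|^{-1}$ for
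$b\notin\{0,a\}$ and $\varpi_a(0)=\varpi_a(a)=0$. In order to use Cauchy estimates,
we allow $\bar z$ in \eqref{symbol} to be replaced by an independent variable $z'$.
By the \emph{bidisc} we mean $\{|z|,|z'|\le\frac14\}$.

\begin{lemma}\label{sym}
\begin{enumerate}[(a)]
\item On the bidisc, $|L_{a,z}(b)|\ge\frac12|L_a(b)|\ge\frac\nu2$ for
$b\notin\{0,a\}$.
\item $\sum_b\varpi_a(b)^{7/4}\lesssim1$, and so $\|\varpi_a\|_{\ell^2}\lesssim1$.
\item If $b_1\ne b_1'$, then $k_a\lesssim|L_a(b)|+|L_a(b')|+|b-b'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $b_1\in\{0,m\}$ and $b\notin\{0,a\}$, then $L_a(b)$ is a non zero integer
multiple of $i\nu$, and $\nu>\frac12$. If $b_1\notin\{0,m\}$, then
\[
|L_a(b)|\ge|b_1(b_1-m)|\ge\tfrac12(|b_1|+|b_1-m|)\ge\tfrac m2 .
\]
This gives (a). In (b) the two rows $b_1=0,m$ contribute $O(1)$. Any other row
contributes $O(|b_1(b_1-m)|^{-3/4})$, and we sum by the Cauchy--Schwarz inequality.
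For (c) let $d=b-b'$. The imaginary part of $L_a(b)-L_a(b')$ is $\nu(d_2-nd_1/m)$,
which gives the bound on $|n|/m$. Moreover either $m=|d_1|$, or one of $b_1,b_1'$
is not in $\{0,m\}$. This gives the bound on $m$.
\end{proof}

From (a) and (c) we obtain
\begin{equation}\label{gain}
\varpi_a(b)\varpi_a(b')\lesssim\frac{|b-b'|}{k_a}\quad(b_1\ne b_1'),\qquad
\varpi_a(b)\lesssim\frac{|b|}{k_a}\quad(b_1\ne0).
\end{equation}

\subsection{Reduction to a $2\times2$ matrix}

Let $\Gamma=\Gamma_{a,z}$ be the multiplier with symbol $1/L_{a,z}(b)$ for
$b\notin\{0,a\}$ and $0$ for $b\in\{0,a\}$. By Lemma \ref{sym} it is bounded from
$L^2$ to $L^\infty$. Products such as $u\Gamma$ and $\Gamma u$ denote operators,
while $\Gamma(u)$ is a function. We call $a$ \emph{regular} for $u$ if, on the
whole bidisc, $1-u\Gamma$ is invertible on $L^2$ and
\[
h[u]=(1-u\Gamma)^{-1}(u),\qquad A=\widehat{h[u]}(0),\qquad V=\widehat{h[u]}(a)
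\]
satisfy $|A|,|V|\le10^{-3}$. The functions $A$ and $V$ are holomorphic in $(z,z')$.
Their restrictions to $z'=\bar z$ are therefore $\frac1{10}$-Lipschitz on $\D$. In
particular $A$ has a unique fixed point $z_u\in\D$, and we set
$\beta_a(u)=V(z_u)$.

\begin{lemma}\label{oval}
Let $a$ be regular for $u$. Then $O_a(u)=\{z\in\D:|z-A(z)|=|V(z)|\}$, and this set
meets every half line issued from $z_u$. Moreover
\begin{equation}\label{Jbeta}
\tfrac45|\beta_a|\le|z-z_u|\le\tfrac54|\beta_a|\ \text{ on }O_a(u),\qquad
\tfrac45|\beta_a|\le J_a^{1/2}\le\tfrac54|\beta_a| .
\end{equation}
On the set of those $u$ for which $a$ is regular, $J_a$ is continuous in the $L^2$
norm.
\end{lemma}

\begin{proof}
Let $\phi_0=\hat\phi(0)+\hat\phi(a)e_a$. The equation $L_{a,z}\phi=u\phi$ is
equivalent to
\[
\phi=\phi_0+\Gamma(h),\qquad h=(1-u\Gamma)^{-1}(u\phi_0),\qquad
z\hat\phi(0)=\hat h(0),\qquad \bar z\hat\phi(a)=\hat h(a).
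\]
Since $L_{a,z}(a-b)=\overline{L_{a,z}(b)}$, the map $f\mapsto e_a\bar f$ commutes
with $\Gamma$, and it also commutes with $u$. Hence the last two equations form a
linear system with matrix
$\left(\begin{smallmatrix}z-A&-\bar V\\-V&\bar z-\bar A\end{smallmatrix}\right)$.
This proves the description of $O_a(u)$.

The function $|z-A|-|V|$ is non positive at $z_u$ and positive on $\partial\D$, so
it vanishes on each half line. The Lipschitz bounds give the first part of
\eqref{Jbeta}. The convex hull is then contained between two discs, which gives the
second part. Finally, $O_a(u)$ consists of the fixed points of the contractions
$A+e^{i\vartheta}V$, $\vartheta\in\R$. They depend continuously on $u\in L^2$,
uniformly in $\vartheta$, and so does the area of their convex hull.
\end{proof}

\subsection{Explicit structure of the integrals of motion}

Let $\theta(a)=\chi(|a|/M)|a/M|^{2s}$ and $\theta_+=\theta\one_{\{a_1>0\}}$.

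\begin{proposition}\label{structure}
For every $K$ there is $M_K$ such that every $a\in\Z^2_+$ with $|a|\ge M_K/2$ is
regular for every $u\in B_K$, and the following holds. Let $M\ge M_K$ and let
$w\in B_K$ satisfy $w=P_{M/200}w$. There is a Hermitian matrix
$q=q_M^w(c,c')$, $c,c'\in\Z^2_*$, depending continuously on $w$ and vanishing
unless $M/3<|c|,|c'|<3M$, with these properties.
\begin{enumerate}[(a)]
\item Set $Q_M^w(u,u')=M^{2s}\Re\sum q(c,c')\hat u(c)\overline{\hat u'(c')}$. If
$u\in B_K$ and $\|u-w\|_0\le2K(200/M)^\sigma$, then
\[
E_M(u)=Q_M^w(u,u)+O(M^{-12}).
\]
\item With $d=c-c'$ we have
\[
q(c,c')=\theta_+(c)\delta_{cc'}+q_1(c,c')\overline{\hat w(d)}+q_2(c,c'),
\]
where $q_1$ is real, $|q_1\hat w(d)|+|q_2|\lesssim k_c^{-2}\la d\ra^{-8}$, and
$|q_2|\lesssim k_c^{-3}\la d\ra^{-8}$ if $d_1\ne0$.
\item Uniformly in $N\le\infty$,
\[
\sum_{c\in\Lambda_N}(M/|c|)^{2s}\big(q(c,c)-\theta_+(c)\big)=O(M^{-1/2}).
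\]
\end{enumerate}
\end{proposition}

\begin{proof}
We write $a=(m,n)$ and $k=k_a$. Let $\W^j$ be the Banach algebra with norm
$\sum\la b\ra^j|\hat f(b)|$, and let $O_j(\cdot)$ denote a bound in $\W^j$. Since
$\sigma\ge18$, the ball $B_K$ is bounded in $\W^{16}$.

\medskip\noindent\emph{Step 1: Bloch functions.}
Let $u\in B_K$. By \eqref{gain} the matrix elements of $\Gamma u\Gamma$ are
$O(k^{-1}|b-b'||\hat u(b-b')|)$ on the bidisc. So $(u\Gamma)^2$ and $(\Gamma u)^2$
have norm $O(k^{-1})$ on $L^2$ and on $\W^j$, $j\le15$. By \eqref{k1}, for $|a|$
large the operators $1-u\Gamma$ and $1-\Gamma u$ have uniformly bounded inverses on
these spaces. The function $\phi[u]=(1-\Gamma u)^{-1}(1)$ satisfies
\[
h[u]=u\phi[u],\qquad
\phi[u]-1=\Gamma(h[u])=(1-\Gamma u)^{-1}\Gamma(u)=O_{15}(k^{-1}).
\]
Thus $A=O(k^{-1})$ and $V=\hat u(a)+O(k^{-1})$, and $a$ is regular when $|a|$ is
large.

From now on $M/2\le|a|\le2M$. We set $\phi=\phi[w]$ and
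$\phi^*=(1-\Gamma^tw)^{-1}(1)$, where $\Gamma^t$ has symbol $\Gamma(-b)$. It is the
transpose of $\Gamma$ for the pairing $\int fg$.

Let $M'=M/100$ and consider the submultiplicative weight
$\omega(b)=(1+M')^{\sigma|b|/(2M')}$. The support of $\hat w$ lies in
$\{|b|\le M'\}$, where $\omega(b)\le\la b\ra^{\sigma/2}$ by concavity of the
logarithm. So $\sum|b|\omega(b)|\hat w(b)|\lesssim1$, and the previous argument
bounds $\phi$ and $\phi^*$ in the algebra with weight $\omega$. Since
$\omega(b)\ge(M')^{5\sigma}$ for $|b|\ge M/10$, we obtain on the bidisc
\begin{equation}\label{tail}
V[w]=O(M^{-4\sigma}),\qquad
(1-P_{M/10})(\phi\,\overline{\phi^*})=O_{15}(M^{-4\sigma}).
\end{equation}
Let $T$ be the real differential of $z\mapsto z-A[w](z)$ at $z_w$. We define
\[
f_a=(\det T)^{-1/2}P_{M/10}(\phi\,\overline{\phi^*})\big|_{z=z_w},\qquad
q(c,c')=\sum_a\theta_+(a)\hat f_a(a-c)\overline{\hat f_a(a-c')}.
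\]
The assertions on the support and the continuity of $q$ are clear, and
$Q^w_M(u,u)=M^{2s}\sum_a\theta_+(a)|\widehat{f_au}(a)|^2$.

\medskip\noindent\emph{Step 2: proof of (a).}
The resolvent identity reads
\[
h[u]-h[w]=(1-w\Gamma)^{-1}\big((u-w)\phi[u]\big).
\]
Hence $h[u]-h[w]$ and $\phi[u]-\phi$ are $O(M^{-\sigma})$ in $L^2$. Together with
\eqref{tail}, this shows that $A[u]-A[w]$ and $V[u]$ are $O(M^{-\sigma})$ on the
bidisc. Their derivatives obey the same bound on $\D$, and
$z_u-z_w=O(M^{-\sigma})$.

For $z'=\bar z$ the map $f\mapsto e_{-a}\bar f$ commutes with $\Gamma^t$ and $w$,
so $(1-\Gamma^tw)^{-1}(e_{-a})=e_{-a}\overline{\phi^*}$. Using also \eqref{tail} and
$\widehat{f_aw}(a)=0$, we find
\[
V[u](z_w)=V[w](z_w)+\int e_{-a}\overline{\phi^*}(u-w)\phi[u]
=(\det T)^{1/2}\,\widehat{f_au}(a)+O(M^{-2\sigma}).
\]
By \eqref{Jbeta}, each $z\in O_a(u)$ is within $O(M^{-\sigma})$ of $z_u$ and of
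$z_w$. Taylor's formula in the equation of $O_a(u)$ therefore gives
\[
|T(z-z_u)|=|V[u](z_w)|+O(M^{-2\sigma}),\qquad z\in O_a(u).
\]
Since $O_a(u)$ meets every half line from $z_u$, its convex hull lies between two
ellipses of the form $\{|T(z-z_u)|\le r\}$, whose area is $\pi r^2/\det T$. Hence
$J_a(u)=|\widehat{f_au}(a)|^2+O(M^{-3\sigma})$. Summing over $a$ produces an error
$M^{2s+2-3\sigma}=M^{6-\sigma}\le M^{-12}$.

\medskip\noindent\emph{Step 3: expansion of $f_a$.}
Here $z=z_w=O(k^{-1})$. Let $\zeta=m+i\nu n/m$, so that $|\zeta|$ is comparable to
$k$. For $b_1\ne0$ we have $L_{a,z}(b)=-b_1\zeta+O(|b_1||b|)$, and by \eqref{gain}
\begin{equation}\label{Gexp}
\Gamma_{a,z}(b)=-\frac1{b_1\zeta}+O\Big(\frac{|b|^2}{k^2}\Big),\qquad
\Gamma_{a,z}(b)-\Gamma_{a,0}(b)=O\Big(\frac{|b|^3}{k^3}\Big).
\end{equation}
The first formula holds at $b=a$ too, since $k\le2|a|$. It also holds for $z=0$.

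Let $D=-i\partial_x$ and $\hat W(b)=\hat w(b)/b_1$. The function $W$ is purely
imaginary and $wW=\frac12D(W^2)$ has zero mean in $x$. By \eqref{Gexp},
$\Gamma(w)=-W/\zeta+O_{14}(k^{-2})$ and $\Gamma(wW)=O_{14}(k^{-1})$. Hence
\[
\phi-1-\Gamma(w)=(1-\Gamma w)^{-1}\Gamma\big(w\Gamma(w)\big)=O_{14}(k^{-2}).
\]
It follows that $w(\phi-1)=-wW/\zeta+O_{14}(k^{-2})$. We insert this in
$\phi-1-\Gamma(w)=\Gamma(w(\phi-1))$, and apply \eqref{gain} and \eqref{Gexp} to
the part with zero mean in $x$. The result is
\[
\phi=1+\Gamma_{a,0}(w)+\frac{W^2}{2\zeta^2}+Y+O_{12}(k^{-3}).
\]
Here and below $Y$ stands for some function of $y$ alone which is
$O_{12}(k^{-2})$. The same expansion holds for $\phi^*$, with $\Gamma^t$ and
$-\zeta$ in place of $\Gamma$ and $\zeta$. In particular
\begin{equation}\label{mod}
\phi\phi^*=1+O_{12}(k^{-2}).
\end{equation}

Next we compute $\det T=|1-\partial_zA|^2-|\partial_{\bar z}A|^2$, where $A=A[w]$.
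For $\partial=\partial_z$ or $\partial_{\bar z}$ we have
$\partial\Gamma=-\Gamma(\partial L_{a,z})\Gamma$, so that
\[
\partial A=\int w\phi^*\,(\partial\Gamma)(w\phi)
=-\int(\phi^*-1)\,(\partial L_{a,z})(\phi-1).
\]
Now $\partial_zL_{a,z}=1-D/m$, $\partial_{\bar z}L_{a,z}=D/m$ and
$\int\phi=\int\phi^*=1$. Therefore
\[
1-\partial_zA=\int\phi\phi^*-\eta,\qquad \partial_{\bar z}A=-\eta,\qquad
\eta=\frac1m\int(\phi^*-1)D(\phi-1).
\]
Since $\int WDW=0$, we have $\eta=O(m^{-1}k^{-3})$. By \eqref{k1}, both
$m^{-1}k^{-3}$ and $k^{-4}$ are $O(M^{-1}k^{-2})$. With \eqref{mod} we conclude that
\[
\det T=\|\phi\phi^*\|_0^2+O(M^{-1}k^{-2})=1+O(k^{-2}).
\]
As $|\phi\overline{\phi^*}|=|\phi\phi^*|$, this and \eqref{tail} give
\begin{equation}\label{norm}
\|f_a\|_0^2=1+O(M^{-1}k_a^{-2}).
\end{equation}

Define the real quantities
\[
\tau(a)=\Re\frac1\zeta=\frac{m^3}{m^4+\nu^2n^2},\qquad
\kappa_a(b)=2\Re\Gamma_{a,0}(b)=-\frac{2\tau(a)}{b_1}+O\Big(\frac{|b|^2}{k_a^2}\Big).
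\]
Multiplying the expansions of $\phi$ and $\overline{\phi^*}$, and recalling that
$\bar W=-W$, we obtain for $f_a^\circ=f_a-1$
\begin{equation}\label{fexp}
f_a^\circ=\sum_b\kappa_a(b)\hat w(b)e_b+2\tau(a)^2W^2+Y+O_{12}(k_a^{-3})
=-2\tau(a)W+O_{12}(k_a^{-2}).
\end{equation}

\medskip\noindent\emph{Step 4: proof of (b).}
Extend $\tau$ by zero to $a_1\le0$. It is then $C^1$ on $\R^2\setminus\{0\}$, and for
$|a|\ge1$ we have $\tau\lesssim|a_1|k_a^{-2}\le k_a^{-1}$ and
$|\nabla\tau|\lesssim k_a^{-2}$. Since $|\nabla\theta|\lesssim M^{-1}$, we get
$|\nabla(\theta\tau^j)|\lesssim k_a^{-j-1}$ for $j=1,2$. By \eqref{k2},
\begin{equation}\label{lip}
|(\theta\tau^j)(a)-(\theta\tau^j)(c)|\lesssim\la a-c\ra^{j+2}k_c^{-j-1},\qquad
a\in\Z^2,\ c\in\Z^2_* .
\end{equation}
By definition of $q$,
\begin{equation}\label{qexp}
q(c,c')-\theta_+(c)\delta_{cc'}
=\theta_+(c)\overline{\hat f^\circ_c(d)}+\theta_+(c')\hat f^\circ_{c'}(-d)
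+\sum_a\theta_+(a)\hat f^\circ_a(a-c)\overline{\hat f^\circ_a(a-c')}.
\end{equation}
We insert the first expression of \eqref{fexp} in the first two terms, and the
second expression in the sum. We use \eqref{k2} to replace $k_{c'}$ and $k_a$ by
$k_c$ in the errors.

The terms linear in $w$ vanish if $d_1=0$. Otherwise they equal
$q_1\overline{\hat w(d)}$ with the real coefficient
\[
q_1=\theta_+(c)\kappa_c(d)+\theta_+(c')\kappa_{c'}(-d)
=\frac2{d_1}\big((\theta\tau)(c')-(\theta\tau)(c)\big)+O(\la d\ra^4k_c^{-2}).
\]
By \eqref{lip}, $q_1=O(\la d\ra^4k_c^{-2})$, while $|\hat w(d)|\lesssim\la d\ra^{-16}$.

The terms $Y$ contribute only when $d_1=0$, and then by
$O(k_c^{-2}\la d\ra^{-8})$. Up to an error $O(k_c^{-3}\la d\ra^{-8})$, what remains
of \eqref{qexp} is
\[
2\big((\theta\tau^2)(c)+(\theta\tau^2)(c')\big)\widehat{W^2}(-d)
+4\sum_{a\in\Z^2}(\theta\tau^2)(a)\hat W(a-c)\overline{\hat W(a-c')}.
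\]
By \eqref{lip} we may replace $\theta\tau^2$ everywhere by its value at $c$, with an
error of the same size. The resulting expression is zero, because
$\overline{\hat W(b)}=-\hat W(-b)$. This proves (b).

\medskip\noindent\emph{Step 5: proof of (c).}
The quantity to be estimated is
\[
\sum_{a\in\Z^2_+}\chi\Big(\frac{|a|}M\Big)\Big[\sum_b|\hat f_a(b)|^2
\Big(\frac{|a|}{|a-b|}\Big)^{2s}\one_{\Lambda_N}(a-b)-\one_{\Lambda_N}(a)\Big].
\]
For $b\ne0$ we have $|\hat f_a(b)|^2\lesssim k_a^{-2}\la b\ra^{-24}$. On the support
of $\hat f_a$ we have $(|a|/|a-b|)^{2s}=1+O(|b|/M)$. By \eqref{norm} the bracket is
thus bounded by a constant times
\[
M^{-1}k_a^{-2}+k_a^{-2}\sum_b\la b\ra^{-24}
|\one_{\Lambda_N}(a-b)-\one_{\Lambda_N}(a)| .
\]
By \eqref{k1} the first term sums to $O(M^{-1/2})$. For fixed $b$ the two indicator
functions differ only if $a_1=b_1$ or $\big||a|_\infty-N\big|\le|b|$. Again by
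\eqref{k1}, the sum of $k_a^{-2}$ over these $a$, with $M/2\le|a|\le2M$, is
$O(|b|^2M^{-1}+|b|M^{-1/2})$. Summing over $b$ ends the proof.
\end{proof}

Part (b) and Schur's test give, for real $j,j'$ in a bounded range,
\begin{equation}\label{schur}
|Q_M^w(u,u')|\lesssim M^{2s-j-j'}\|u\|_j\|u'\|_{j'} .
\end{equation}

\section{Control of the Sobolev Norms}\label{sec:sob}

Here we prove the a priori bound which makes the Gibbs measure finite on invariant
sets.

\begin{proposition}\label{bound}
For every $K$ there is $K'$ such that $\Phi_tB_K\subset B_{K'}$ for all $t\in\R$.
\end{proposition}

We cannot use Proposition \ref{structure}, as its threshold $M_K$ depends on the
norm that we want to bound. We need two lemmas which rely only on conserved
information. The first one uses the Miura transform, as was done on other domains
in \cite{KeM,MT}.

\begin{lemma}\label{miura}
Let $u_0\in B_K$ and $u(t)=\Phi_tu_0$. Then $|\hat u(t,a)|\lesssim m^2/\la n\ra$ for
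all $t$ and all $a=(m,n)\in\Z^2_*$.
\end{lemma}

\begin{proof}
Let $\mu=\nu n/(2m)$. By the existence of a principal eigenvalue for periodic
parabolic operators (the Krein--Rutman theorem, see \cite{He}), there are
$\alpha\in\R$ and a classical solution $\phi>0$ on $\T^2$ of
\[
\nu\phi_y-\phi_{xx}-2\mu\phi_x+\alpha\phi=u\phi .
\]
If a real $\psi$ solves the same equation with some $\lambda>\alpha$ in place of
$\alpha$, the maximum principle for $\psi/\phi$ gives $\psi=0$. So $\alpha$ is the
largest real number for which there is a non trivial solution. By Lemma \ref{iso} it
does not depend on $t$.

The function $\xi=\log\phi$ solves
\[
\nu\xi_y-\xi_{xx}-2\mu\xi_x-\xi_x^2+\alpha=u .
\]
Averaging gives $\alpha=\|\xi_x\|_0^2$. Taking the Fourier coefficient at $a$ gives
$\hat u(a)=m^2\hat\xi(a)-\widehat{\xi_x^2}(a)$. Hence
$|\hat u(t,a)|\le|m|\sqrt\alpha+\alpha$.

We estimate $\alpha$ at $t=0$. Let $g$ be the solution with zero mean of
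$\nu g_y-g_{xx}-2\mu g_x=u_0$. At a maximum point of $\xi-g$ we find
$\alpha\le g_x^2$. Moreover
\[
\|g_x\|_{L^\infty}\le\sum_b\frac{|\hat u_0(b)|}{|b_1+i(\nu b_2/b_1-2\mu)|}
\lesssim\frac1{\la\mu\ra}\sum_b|b||\hat u_0(b)|\lesssim\frac{|m|}{\la n\ra}.
\]
Since also $\|g_x\|_{L^\infty}\lesssim1$, the lemma follows.
\end{proof}

Let $0<\varepsilon<1$. By Lemma \ref{sym}(b) there is $C_\varepsilon$ such that the
sets $S_a=\{b:|L_a(b)|\le C_\varepsilon\}$ satisfy
$\|\varpi_a\one_{S_a^c}\|_{\ell^2}\le\varepsilon^2$ for all $a\in\Z^2_+$. Note that
$0,a\in S_a$.

\begin{lemma}\label{paths}
Let $\mathcal A\subset\Z^2_+$ and $Z\subset\Z^2$ satisfy $S_a-S_a\subset Z$ for all
$a\in\mathcal A$. Let $u\in H^\sigma$ with $\|u\|_0\le K$ and
$\|\hat u\one_Z\|_{\ell^2}\le\varepsilon$. If $\varepsilon\le\varepsilon_0(K,s)$,
then every $a\in\mathcal A$ is regular for $u$ and
\[
\|\beta_a-\hat u(a)\|_{\ell^2(\mathcal A)}\le C\varepsilon^2,\qquad
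\big\||a|^\sigma(\beta_a-\hat u(a))\big\|_{\ell^2(\mathcal A)}
\le C\varepsilon\|u\|_\sigma ,
\]
with $C=C(K,s)$.
\end{lemma}

\begin{proof}
In the sum $\sum_{b,b'}\varpi_a(b)|\hat u(b-b')|\varpi_a(b')|\hat f(b')|$, either one
of $b,b'$ is outside $S_a$ or $b-b'\in Z$. By the Cauchy--Schwarz inequality the sum
is $O(\varepsilon\|f\|_0)$. Hence $(u\Gamma)^2$ has norm $O(\varepsilon)$ on $L^2$,
and $h[u]=\sum_{j\ge0}(u\Gamma)^j(u)$ on the bidisc. For $c\in\{0,a\}$ the Fourier
coefficient at $c$ of the $j$-th term is
\[
\sum_{b^1,\dots,b^j}\ \prod_{i=1}^j\Gamma(b^i)\prod_{i=0}^j\hat u(b^{i+1}-b^i),
\qquad b^0=0,\quad b^{j+1}=c .
\]
We split this sum according to the set $I=\{i:b^i\notin S_a\}\subset\{1,\dots,j\}$.
If $i,i+1\notin I$ then $b^{i+1}-b^i\in Z$, and this happens for at least $j+1-2|I|$
indices $i$. Put $U_i=|\hat u|^2\one_Z$ for these indices and $U_i=|\hat u|^2$ for
the others. By the Cauchy--Schwarz inequality the part corresponding to $I$ is at
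most
\[
C^j\varepsilon^{2|I|}\,(U_0*\dots*U_j)(c)^{1/2},
\]
uniformly on the bidisc. The $U_i$ do not depend on $a$, and there are $2^j$ sets
$I$. So the $j$-th term is at most $(C\varepsilon)^{j+1}$ at $c=0$, and for $c=a$
its supremum on the bidisc obeys the same bound in $\ell^2(\mathcal A)$. The term
$j=0$ is $\hat u(c)$. This proves regularity and the first estimate.

For the second estimate we use
$|a|^{2\sigma}\le(j+1)^{2\sigma}\sum_i|b^{i+1}-b^i|^{2\sigma}$. One factor is now
bounded by $\|u\|_\sigma$, and at least $j-2|I|$ of the others are still bounded by
$\varepsilon$. The $j$-th term is thus at most $(C\varepsilon)^j\|u\|_\sigma$, and we
sum over $j\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
Let $u_0\in B_K$, so that $\|u(t)\|_0\le K$ for all $t$. Fix $\varepsilon$ small in
terms of $K$ and $s$. If $a$ is regular for $u_0$ and $u(t)$, then \eqref{Jbeta} and
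the conservation of $J_a$ give
\begin{equation}\label{two}
|\beta_a(u(t))|\le2|\beta_a(u_0)| .
\end{equation}

We first treat large $a_1$. If $m_0$ is large and $a_1\ge m_0$, then $S_a$ is
contained in the rows $b_1\in\{0,a_1\}$. So we may take
$\mathcal A=\{a_1\ge m_0\}$ and $Z=\{b_1=0\}\cup\{|b_1|\ge m_0\}$. Let
$r(t)=\|\hat u(t)\|_{\ell^2(\mathcal A)}$, so that
$\|\hat u(t)\one_Z\|_{\ell^2}=\sqrt2\,r(t)$. Increasing $m_0$, we have
$r(0)\le\varepsilon/8$ for all $u_0\in B_K$. As long as $r(t)\le\varepsilon/2$,
Lemma \ref{paths} and \eqref{two} give
\[
r(t)\le2r(0)+3C\varepsilon^2<\varepsilon/2 .
\]
By continuity $r(t)\le\varepsilon/2$ for all $t$.

Lemma \ref{miura} controls the finitely many remaining rows. Thus there is $N_0$,
depending only on $K$ and $s$, such that
$\|\hat u(t)\one_Z\|_{\ell^2}\le\varepsilon$ for all $t$, where now
$Z=\{b_1=0\}\cup\{|b|>N_0\}$. By Lemma \ref{sym}(c) and \eqref{k1} there is $N_1$
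such that $S_a-S_a\subset Z$ for $a\in\mathcal A=\{a\in\Z^2_+:|a|>N_1\}$. The second
estimate of Lemma \ref{paths} and \eqref{two} yield
\[
\|u(t)\|_\sigma\le N_1^\sigma K+\sqrt2\,\big(2K+2C\varepsilon K
+C\varepsilon\|u(t)\|_\sigma\big).
\]
The last term is absorbed in the left hand side.
\end{proof}

\section{Convergence of the Integrals of Motion}\label{sec:con}

We turn to the estimates with respect to $\gamma_s$. The first proposition produces
the density.

\begin{proposition}\label{conv}
For $M\ge M_K$, $N\le\infty$ and $p\ge2$,
\begin{equation}\label{RM}
\big\|\one_{\{P_Nu\in B_K\}}R_M(P_Nu)\big\|_{L^p(\gamma_s)}\lesssim pM^{-1/4}.
\end{equation}
Moreover, for every $\lambda>0$,
\begin{equation}\label{expR}
\sup_{N\le\infty}\int_{\{P_Nu\in B_K\}}
\exp\Big(\lambda\sum_M|R_M(P_Nu)|\Big)d\gamma_s<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Let $v=P_Nu\in B_K$ and $w=P_{M/200}v$. Then $w\in B_K$, and by Proposition
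\ref{structure}(a)
\[
R_M(v)=\Re\sum_{c,c'\in\Lambda_N}\Xi(c,c')g_c\bar g_{c'}+O(M^{-12}),\qquad
\Xi(c,c')=\frac{M^{2s}}{|c|^s|c'|^s}\big(q_M^w(c,c')-\theta_+(c)\delta_{cc'}\big).
\]
The variables $g_c$ that occur have $|c|>M/3$, so they are independent of $w$. We
enlarge the event $\{v\in B_K\}$ to $\{w\in B_K\}$ and condition on $w$. By
Proposition \ref{structure}(c), $\Tr\Xi=O(M^{-1/2})$. By part (b) and \eqref{k1},
\[
\|\Xi\|_{HS}^2\lesssim\sum_{M/3<|c|<3M}k_c^{-4}\lesssim M^{-1/2}.
\]
So \eqref{RM} follows from Lemma \ref{wick}.

Given $\lambda$, choose $M_1\ge M_K$ so large that the $L^p$ norm of
$\lambda\one_{\{P_Nu\in B_K\}}\sum_{M\ge M_1}|R_M(P_Nu)|$ is at most $p/4$ for all
$p\ge2$. Lemma \ref{expo} applies to this sum. The terms with $M<M_1$ are bounded on
$B_K$, since $J_a\le1$.
\end{proof}

The second proposition concerns the defect in the conservation of $E_M$ along the
Galerkin flow. For $v=P_Nv\in B_K$ and $M\ge M_K$ we set
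\begin{equation}\label{DN}
r_N(v)=3(1-P_N)\partial_x(v^2),\qquad
D_{N,M}(v)=2Q_M^w(r_N(v),v),\quad w=P_{M/200}v,
\end{equation}
and $D_N=\sum_{M\ge M_K}D_{N,M}$. By the support of $q$, $D_{N,M}$ vanishes unless
$N/3<M<5N$.

\begin{proposition}\label{defect}
$\big\|\one_{\{P_Nu\in B_K\}}D_N(P_Nu)\big\|_{L^2(\gamma_s)}\lesssim N^{-1/4}$.
\end{proposition}

\begin{proof}
It suffices to consider one $M$ with $N/3<M<5N$. Write $v^2=2wv-w^2+(v-w)^2$. The
term $w^2$ has no frequencies $|c|>M/3$. The Fourier coefficients of $(v-w)^2$ are
$O(M^{-2\sigma})$, so this term contributes $O(M^{2s+3-3\sigma})=O(M^{-1})$. Hence
\[
D_{N,M}(v)=12\Re\sum_{c',c''\in\Lambda_N}\Xi(c'',c')g_{c''}\bar g_{c'}+O(M^{-1}),
\]
where now
\[
\Xi(c'',c')=\frac{M^{2s}}{|c'|^s|c''|^s}\sum_{|c|_\infty>N}
ic_1\,q(c,c')\,\hat w(c-c'').
\]
Only $|c'|,|c''|>M/4$ occur, and we condition on $w\in B_K$ as before. In the sum
$c\ne c'$ and $|c_1|\le k_c$. By Proposition \ref{structure}(b),
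\[
|\Xi(c'',c')|\lesssim\sum_{|c|_\infty>N}k_c^{-1}\la c-c'\ra^{-8}\la c-c''\ra^{-8}.
\]
The Cauchy--Schwarz inequality and \eqref{k1} give
\begin{equation}\label{layer}
\|\Xi\|_{HS}^2\lesssim\sum_{|c|_\infty>N}\ \sum_{c'\in\Lambda_N}
k_c^{-2}\la c-c'\ra^{-8}\lesssim\sum_{j>N}j^{-1/2}(j-N)^{-6}\lesssim N^{-1/2}.
\end{equation}
In the trace we have $c''=c'$, so only the terms with $d=c-c'$, $d_1\ne0$, are
present. The contribution $ic_1q_1|\hat w(d)|^2$ is purely imaginary, and
$|c_1q_2\hat w(d)|\lesssim k_c^{-2}\la d\ra^{-8}$. So $|\Re\Tr\Xi|$ is bounded by the
same double sum as in \eqref{layer}. Lemma \ref{wick} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:fin}

It remains to deal with the dynamics. Let $\Phi^N_t$ be the flow on $P_NH^\sigma$ of
\begin{equation}\label{gal}
v_t+v_{xxx}+\partial_x^{-1}v_{yy}+6vv_x=r_N(v).
\end{equation}
This is the Galerkin truncation of \eqref{kp}. It conserves $\|v\|_0$, so it is
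global. It is Hamiltonian, so it preserves the Lebesgue measure. We fix $K$ and
$t_0\ge1$, on which the constants may now depend. For $u\in B_K$ we write
$v(t)=\Phi_t^NP_Nu$.

\begin{lemma}\label{approx}
There is $K_1$ such that, for $N$ large, all $u\in B_K$ and $|t|\le t_0$,
\[
v(t)\in B_{K_1},\qquad \|v(t)-\Phi_tu\|_0\lesssim N^{1-\sigma}.
\]
\end{lemma}

\begin{proof}
Let $K'$ be as in Proposition \ref{bound}. For any solution $\tilde u$ of \eqref{kp}
the energy estimate for the difference is
\begin{equation}\label{diff}
\Big|\frac d{dt}\|v-\tilde u\|_0\Big|
\lesssim\|\tilde u_x\|_{L^\infty}\|v-\tilde u\|_0+\|r_N(v)\|_0 .
\end{equation}
As long as $v\in B_{K_1}$ we have $\|r_N(v)\|_0\lesssim K_1^2N^{1-\sigma}$, which
gives the $L^2$ bound. By interpolation, $\|\nabla v\|_{L^\infty}\le CK'+1$ once $N$
is large in terms of $K_1$. The standard commutator estimate
$|\frac d{dt}\|v\|_\sigma|\le C\|\nabla v\|_{L^\infty}\|v\|_\sigma$ then gives
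$\|v(t)\|_\sigma\le Ke^{C(CK'+1)t_0}$. We take $K_1$ equal to twice this number and
conclude by continuity.
\end{proof}

Choose $K_2\ge K+K_1$ such that $\Phi_tB_{K_1}\subset B_{K_2}$ for all $t$. From now
on Propositions \ref{structure}, \ref{conv} and \ref{defect} are used with $K_2$ in
place of $K$. We set $M_*=M_{K_2}$ and
\[
\mathcal E(v)=\sum_{M\ge M_*}E_M(v),\qquad v=P_Nv\in B_{K_2}.
\]
The series converges, since Proposition \ref{structure}(a) gives
$E_M(v)=O(M^{-12})$ for $M\ge5N$.

\begin{lemma}\label{almost}
As $N\to\infty$, uniformly in $u\in B_K$ and $0\le t\le t_0$,
\[
\mathcal E(v(t))-\mathcal E(v(0))-\int_0^tD_N(v(t'))\,dt'\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $\Delta_{N,M}=E_M(v(t))-E_M(v(0))-\int_0^tD_{N,M}(v(t'))dt'$. Fix $M\ge M_*$.
Then $D_{N,M}=0$ for large $N$. By Lemma \ref{oval}, $E_M$ is uniformly continuous
on $B_{K_2}$ in the $L^2$ norm, for which this ball is compact. Since $E_M$ is
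conserved by $\Phi_t$, Lemma \ref{approx} shows that $\Delta_{N,M}\to0$ uniformly.
It is thus enough to prove that
\begin{equation}\label{claim}
|\Delta_{N,M}|\lesssim M^{-1}
\end{equation}
for all sufficiently large $M$ and $N$. This is clear for $M\ge5N$, so we assume
$M<5N$.

Let $\delta_0=M^{-11}$, $0<\delta\le\delta_0$ and
$\tilde u=\Phi_\delta v(t-\delta)\in B_{K_2}$. Then
$E_M(\tilde u)=E_M(v(t-\delta))$. By \eqref{diff},
$\|v(t)-\tilde u\|_0\lesssim\delta N^{1-\sigma}\lesssim M^{-\sigma-10}$. So for large
$M$, Proposition \ref{structure}(a) applies to both $v(t)$ and $\tilde u$ with the
same $w=P_{M/200}v(t)$, and
\[
E_M(v(t))-E_M(v(t-\delta))=Q_M^w\big(v(t)-\tilde u,\,v(t)+\tilde u\big)+O(M^{-12}).
\]
Solutions of \eqref{kp} and \eqref{gal} that stay in $B_{K_2}$ have first time
derivative bounded in $H^{\sigma-3}$ and second time derivative bounded in
$H^{\sigma-6}$, uniformly in $N$. By Taylor's formula,
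\[
\|v(t)-\tilde u-\delta\,r_N(v(t))\|_{\sigma-6}\lesssim\delta^2,\qquad
\|\tilde u-v(t)\|_{\sigma-3}\lesssim\delta .
\]
Also $\|r_N(v)\|_{\sigma-1}\lesssim1$. By \eqref{schur} we obtain
$|D_{N,M}|\lesssim M^5$ and
\begin{equation}\label{step}
E_M(v(t))-E_M(v(t-\delta))=\delta D_{N,M}(v(t))+O(\delta^2M^{10}+M^{-12}).
\end{equation}
We take $\delta=\delta_0$, divide by $\delta_0$ and integrate in time:
\[
\frac1{\delta_0}\int_{t-\delta_0}^tE_M(v(t'))dt'
-\frac1{\delta_0}\int_{-\delta_0}^0E_M(v(t'))dt'
=\int_0^tD_{N,M}(v(t'))dt'+O(M^{-1}).
\]
By \eqref{step} with $\delta\le\delta_0$, the two averages differ from $E_M(v(t))$
and $E_M(v(0))$ by $O(M^{-6})$. This proves \eqref{claim}.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
(a) The balls $B_K$ exhaust $H^\sigma$. By \eqref{expR} with $N=\infty$, the series
$\sum_MR_M$ converges absolutely $\gamma_s$-a.s. The remaining claims follow from
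\eqref{expR} and dominated convergence.

\medskip
(b) Define
\[
R'=\sum_{M\ge M_*}R_M-\sum_{M<M_*}H_M,\qquad \rho'=e^{-R'}\gamma_s,\qquad
\rho'_N=\one_{\{P_Nu\in B_{K_2}\}}e^{-R'(P_Nu)}\gamma_s .
\]
By \eqref{expR} the densities of $\rho_N'$ are bounded in $L^2(\gamma_s)$. For
$u\in B_{K_2}$ and $M\ge M_*$ we have $R_M(P_Nu)\to R_M(u)$, by Lemma \ref{oval}.
With \eqref{RM} this shows that $R'(P_Nu)\to R'(u)$ in measure on $B_{K_2}$. Hence
\begin{equation}\label{TV}
\rho'_N\to\rho'\quad\text{in total variation on }B_{K_2}.
\end{equation}

Let $\Omega\subset B_K$ be compact in $H^\sigma$ and let
$\Psi_tu=\Phi_t^NP_Nu+(1-P_N)u$. For $N$ large and $0\le t\le t_0$ we have
$\Psi_t\Omega\subset B_{K_2}$. Since $R'(v)=\mathcal E(v)-\frac12\|v\|_s^2$, on
$\{P_Nu\in B_{K_2}\}$ the measure $\rho_N'$ is a constant times the product of
$e^{-\mathcal E(v)}dv$ on $P_NH^\sigma$ and of the law of $(1-P_N)u$. Liouville's
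theorem gives, for Borel $F\ge0$,
\begin{equation}\label{cov}
\int_{\Psi_t\Omega}F\,d\rho_N'
=\int_\Omega F(\Psi_tu)\,e^{\mathcal E(v(0))-\mathcal E(v(t))}\,d\rho_N' .
\end{equation}
Let $I_t(u)=\int_0^t|D_N(v(t'))|dt'$. By Lemma \ref{almost}, for $N$ large the
exponential in \eqref{cov} is at least $e^{-2}$ where $I_t\le1$. Therefore
\begin{align*}
\int_\Omega\min(I_{t_0},1)\,d\rho_N'
&=\int_0^{t_0}\!\!\int_\Omega|D_N(v(t))|\one_{\{I_t\le1\}}\,d\rho_N'\,dt\\
&\le e^2t_0\int|D_N(P_Nu)|\,d\rho_N'\lesssim N^{-1/4},
\end{align*}
by the Cauchy--Schwarz inequality and Proposition \ref{defect}. Now take $F=1$ in
\eqref{cov}. Using Lemma \ref{almost}, the inequality $e^{-I}\ge1-\min(I,1)$ and
\eqref{TV}, we get
\[
\liminf_{N\to\infty}\rho_N'(\Psi_t\Omega)\ge\rho'(\Omega),\qquad0\le t\le t_0 .
\]
Let $\Omega_\varepsilon$ be the set of points of $B_{K_2}$ within $L^2$ distance
$\varepsilon$ of $\Phi_t\Omega$. By Lemma \ref{approx},
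$\Psi_t\Omega\subset\Omega_\varepsilon$ for large $N$. So
$\rho'(\Omega_\varepsilon)\ge\rho'(\Omega)$ by \eqref{TV}. Since $\Phi_t\Omega$ is
compact, letting $\varepsilon\to0$ gives
\begin{equation}\label{ineq}
\rho'(\Phi_t\Omega)\ge\rho'(\Omega).
\end{equation}
By inner regularity \eqref{ineq} holds for all Borel sets $\Omega\subset B_K$.

Now $\rho_s=F_*\rho'$, where $F_*=\exp(-\sum_{M<M_*}E_M)$ is a Borel function
invariant under the flow. Applying \eqref{ineq} to the sets
$\Omega\cap\{F_*>\lambda\}$ and integrating in $\lambda$, we obtain
$\rho_s(\Phi_t\Omega)\ge\rho_s(\Omega)$. As $K$ and $t_0$ are arbitrary, this holds
for every Borel set $\Omega\subset H^\sigma$ and every $t\ge0$. The same proof works
for negative times. Applying the inequality to $\Phi_t\Omega$ and $-t$ gives
equality.

\medskip
(c) The sets $X_K$ are closed and invariant. They exhaust $H^\sigma$ by Proposition
\ref{bound}, and $\rho_s(X_K)\le\rho_s(B_K)<\infty$ by (a). For suitable constants
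$c_K>0$, the measure $\sum_{K\in\mathbb N}c_K\one_{X_K}\rho_s$ is an invariant
probability measure equivalent to $\gamma_s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The formula for the density follows from $\gamma_s=G_s^{-1}\rho_s$ and Theorem
\ref{main}(b). By the Cauchy--Schwarz inequality and invariance,
\[
\int_{X_K}\Big(\frac{G_s}{G_s\circ\Phi_{-t}}\Big)^pd\gamma_s
\le\Big(\int_{X_K}G_s^{2p-2}d\rho_s\Big)^{1/2}
\Big(\int_{X_K}G_s^{-2p}d\rho_s\Big)^{1/2},
\]
which is finite by Theorem \ref{main}(a). For $\sigma\le s'<s-1$, the invariant
probability measure of Theorem \ref{main}(c) is carried by the separable invariant
space $H^{s'}$. The Poincar\'e recurrence theorem for $\Phi_1$, applied along a
sequence $s'\uparrow s-1$, and a diagonal argument give the last statement.
\end{proof}

\appendix
\section{Gaussian Measures: Two Estimates}\label{app}

The expectation of $\|u\|_{s'}^2$ under $\gamma_s$ is $\sum|a|^{2s'-2s}$, so
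$\gamma_s(H^{s'})=1$ for $s'<s-1$. We have also used the following standard facts.

\begin{lemma}\label{wick}
Let $\Xi$ be a finitely supported matrix on $\Z^2_*\times\Z^2_*$. For $p\ge2$,
\[
\Big\|\Re\sum_{c,c'}\Xi(c,c')g_c\bar g_{c'}\Big\|_{L^p}
\le|\Re\Tr\Xi|+2p\|\Xi\|_{HS}.
\]
\end{lemma}

\begin{proof}
The variable $F=\sum\Xi(c,c')(g_c\bar g_{c'}-\delta_{cc'})$ belongs to the second
Wiener chaos. By the Wick formula,
\[
\|F\|_{L^2}^2=\sum_{c,c'}\Xi(c,c')\,\overline{\big(\Xi(c,c')+\Xi(-c',-c)\big)}
\le2\|\Xi\|_{HS}^2 .
\]
Nelson's hypercontractive estimate \cite[Theorem I.22]{Si} gives
$\|\Re F\|_{L^p}\le(p-1)\|\Re F\|_{L^2}$.
\end{proof}

\begin{lemma}\label{expo}
If a random variable $F$ satisfies $\|F\|_{L^p}\le p/4$ for all $p\ge2$, then the
expectation of $e^{|F|}$ is bounded by an absolute constant.
\end{lemma}

\begin{proof}
Expand the exponential and use $p^p\le e^pp!$ and $e<4$.
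\end{proof}

\begin{thebibliography}{99}
\bibitem{B93} J. Bourgain, \emph{On the Cauchy problem for the
Kadomtsev--Petviashvili equation}, Geom. Funct. Anal. 3 (1993), 315--341.
\bibitem{B94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and
invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.
\bibitem{CF} A. Chapouto, J. Forlano, \emph{A continuum of invariant measures for
the periodic KdV and mKdV equations}, arXiv:2305.14565.
\bibitem{DTV} Y. Deng, N. Tzvetkov, N. Visciglia, \emph{Invariant measures and long
time behaviour for the Benjamin--Ono equation III}, Comm. Math. Phys. 339 (2015).
\bibitem{dS} A.-S. de Suzzoni, \emph{On the use of normal forms in the propagation
of random waves}, arXiv:1307.0619.
\bibitem{dST} A.-S. de Suzzoni, N. Tzvetkov, \emph{On the propagation of weakly
nonlinear random dispersive waves}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{DM} P. Djakov, B. Mityagin, \emph{Instability zones of periodic
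1-dimensional Schr\"odinger and Dirac operators}, Russian Math. Surveys 61 (2006).
\bibitem{Dr} V. S. Dryuma, \emph{Analytic solution of the two-dimensional
Korteweg--de Vries equation}, JETP Lett. 19 (1974).
\bibitem{FKT} J. Feldman, H. Kn\"orrer, E. Trubowitz, \emph{Riemann Surfaces of
Infinite Genus}, CRM Monograph Series 20, AMS, 2003.
\bibitem{GLV} G. Genovese, R. Luc\`a, D. Valeri, \emph{Gibbs measures associated to
the integrals of motion of the periodic derivative nonlinear Schr\"odinger
equation}, Selecta Math. 22 (2016).
\bibitem{GLV2} G. Genovese, R. Luc\`a, D. Valeri, \emph{Invariant measures for the
periodic derivative nonlinear Schr\"odinger equation}, Math. Ann. 374 (2019).
\bibitem{HST} S. Herr, R. Schippa, N. Tzvetkov, \emph{The Cauchy problem for the
periodic Kadomtsev--Petviashvili--II equation below $L^2$}, arXiv:2407.12222.
\bibitem{He} P. Hess, \emph{Periodic-Parabolic Boundary Value Problems and
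Positivity}, Pitman Research Notes in Mathematics 247, 1991.
\bibitem{KP} B. B. Kadomtsev, V. I. Petviashvili, \emph{On the stability of solitary
waves in weakly dispersing media}, Sov. Phys. Dokl. 15 (1970).
\bibitem{KM} T. Kappeler, B. Mityagin, \emph{Estimates for periodic and Dirichlet
eigenvalues of the Schr\"odinger operator}, SIAM J. Math. Anal. 33 (2001).
\bibitem{KeM} C. E. Kenig, Y. Martel, \emph{Global well-posedness in the energy
space for a modified KP II equation via the Miura transform}, Trans. Amer. Math.
Soc. 358 (2006).
\bibitem{KO} R. Kenyon, A. Okounkov, \emph{Planar dimers and Harnack curves}, Duke
Math. J. 131 (2006).
\bibitem{Kr} I. M. Krichever, \emph{Spectral theory of two-dimensional periodic
operators and its applications}, Russian Math. Surveys 44 (1989).
\bibitem{LRS} J. Lebowitz, H. Rose, E. Speer, \emph{Statistical mechanics of the
nonlinear Schr\"odinger equation}, J. Statist. Phys. 50 (1988).
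\bibitem{MT} T. Mizumachi, N. Tzvetkov, \emph{Stability of the line soliton of the
KP-II equation under periodic transverse perturbations}, Math. Ann. 352 (2012).
\bibitem{NORS} A. Nahmod, T. Oh, L. Rey-Bellet, G. Staffilani, \emph{Invariant
weighted Wiener measures and almost sure global well-posedness for the periodic
derivative NLS}, J. Eur. Math. Soc. 14 (2012).
\bibitem{Po} J. P\"oschel, \emph{Hill's potentials in weighted Sobolev spaces and
their spectral gaps}, Math. Ann. 349 (2011).
\bibitem{Si} B. Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory},
Princeton University Press, 1974.
\bibitem{Tz04} N. Tzvetkov, \emph{Long time bounds for the periodic KP-II equation},
Int. Math. Res. Not. (2004).
\bibitem{Tz15} N. Tzvetkov, \emph{Quasi-invariant Gaussian measures for one
dimensional Hamiltonian PDE's}, Forum Math. Sigma 3 (2015).
\bibitem{Tz24} N. Tzvetkov, \emph{New non degenerate invariant measures for the
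Benjamin--Ono equation}, C. R. Math. Acad. Sci. Paris 362 (2024).
\bibitem{TV} N. Tzvetkov, N. Visciglia, \emph{Gaussian measures associated to the
higher order conservation laws of the Benjamin--Ono equation}, Ann. Sci. \'Ec.
Norm. Sup\'er. 46 (2013).
\bibitem{Zh} P. Zhidkov, \emph{Korteweg--de Vries and Nonlinear Schr\"odinger
Equations: Qualitative Theory}, Lecture Notes in Math. 1756, Springer, 2001.
\end{thebibliography}

\end{document}
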